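\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb}
\usepackage[centering,text={14.5cm,22cm}]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathbb L}
\newcommand{\mm}{\mathfrak m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cW}{\mathcal W}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\oM}{\overline{\mathcal M}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\vir}{\mathrm{vir}}

\begin{document}

\title[Real intersections of two quadrics]{Rationality of real intersections of two quadrics in odd dimension}
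\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a smooth real complete intersection of two quadrics of odd dimension $n\geq 3$ is rational over $\RR$ if and only if it contains a real line. We also prove that, for odd $n\geq3$ and separable $f$ of degree at least $3$, the variety $x_1^2+\dots+x_n^2=f(u)$ is rational over $\RR$ only when $f$ is nonnegative. The obstruction is the evenness of virtual counts of rational curves through a point, defined in Morava $E$-theory. We show that evenness survives blow-ups, and we verify it by deforming the variety over $\CC$ to one with disconnected real locus.
\end{abstract}

\maketitle
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

\subsection{Overview}
Let $X\subset\PP^{n+2}$ be a smooth complete intersection of two quadrics of dimension $n\geq 2$ over a field $k$. If $X$ contains a line defined over $k$, projection from the line shows that $X$ is $k$-rational \cite{CTSS}. Is the existence of a line necessary?

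For $n=3$ the answer is yes, by Hassett--Tschinkel \cite{HT} over $\RR$ and Benoist--Wittenberg \cite{BW} over every field. For $n=2$ and $n=4$ the answer is no: Hassett--Koll\'ar--Tschinkel \cite{HKT} showed that a real fourfold $X$ is rational as soon as $X(\RR)$ is nonempty and connected. Ji--Suzuki \cite{JS} raise the question in all dimensions, and extend the threefold criterion to certain threefolds attached to odd-dimensional $X$. The proofs in \cite{BW,HT,JS} rely on torsors under the intermediate Jacobian of a threefold. They use that centres of blow-ups are points and curves, so they do not apply to $X$ itself when $n\geq5$.

We answer the question over $\RR$ in every odd dimension. The results are stated in \S\ref{s:results}, and the two general tools behind them in \S\ref{s:count} and \S\ref{s:change}.

\subsection{Rationality criteria}\label{s:results}
A real variety is \emph{ruled} if it is birational over $\RR$ to a product $B\times\PP^1$.

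\begin{introthm}\label{A}
Let $X\subset\PP^{n+2}_\RR$ be a smooth complete intersection of two quadrics of odd dimension $n\geq3$ with $X(\RR)\neq\emptyset$. The following are equivalent:
\begin{itemize}
\item[(i)] $X$ contains a real line,
\item[(ii)] $X$ is rational over $\RR$,
\item[(iii)] $X$ is ruled.
\end{itemize}
\end{introthm}

There is no genericity assumption. To our knowledge, for odd $n\geq5$ no such $X$ with connected real locus was known to be irrational over $\RR$. Since the existence of a birational map of bounded degree is a first order condition, Theorem \ref{A} holds over every real closed field by Tarski's principle.

\begin{introthm}\label{B}
Let $n\geq3$ be odd and let $f\in\RR[u]$ be separable of degree at least $3$. The variety
\[x_1^2+\dots+x_n^2=f(u)\]
is rational over $\RR$ if and only if $f\geq0$ on $\RR$. If $f$ changes sign, it is not ruled.
\end{introthm}

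The case $n=3$ includes the threefolds $x^2+y^2+z^2=u\,p(u)$, with $p$ positive, of Colliot-Th\'el\`ene--Pirutka \cite{CTP}. Their real locus is connected, their intermediate Jacobian obstructions vanish, and some are universally $CH_0$-trivial. Their rationality over $\RR$ is left open in \cite{BP,CTP}.

We prove nothing about even $n$ or about stable rationality.

\subsection{Counting curves modulo 2}\label{s:count}
On a suitable blow-up of a ruled variety, exactly one curve of the ruling passes through a general point, and it meets a real divisor exactly once. So a variety is not ruled if all such counts, on all of its blow-ups, are even.

Curves on a blow-up correspond to curves meeting the centre in several \emph{unordered} points. Rational Gromov--Witten invariants then acquire denominators, and parity loses its meaning. We count instead in Morava $E$-theory at the prime $2$, where integrals over orbifolds have no denominators. The \emph{parity property} of Definition \ref{d:parity} asks that all counts of curves joining a point to a real class of positive codimension, subject to arbitrary unordered real conditions, lie in the maximal ideal of the coefficient ring.

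\begin{introthm}\label{C}
The parity property is preserved by blow-ups along smooth real centres. A variety with the parity property is not ruled.
\end{introthm}

The proof, in \S\ref{s:blowup}, is a torus localization.

\subsection{Changing the real structure}\label{s:change}
A real rational curve cannot join two components of the real locus. Curves joining them therefore come in conjugate pairs. The varieties of interest to us have connected real locus, but the counts depend only on complex data. We may thus compute them on any real variety $X^*$ in the same complex deformation class, provided that the real classes of $X$ remain real on $X^*$. This leads to the notion of a \emph{separating model} (Definition \ref{d:model}).

\begin{introthm}\label{D}
A real variety which admits a separating model has the parity property.
\end{introthm}

Theorem \ref{D} is proved in \S\ref{s:model}. We deduce Theorems \ref{A} and \ref{B} in \S\ref{s:quadrics} by constructing separating models. Oddness of $n$ enters only there: it puts the primitive cohomology in odd degree.

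\subsection{Related work}
Specialization methods give stably irrational varieties of the above types over non-archimedean real closed fields \cite{BP,CTPS}.

Theorem \ref{C} is a mod $2$ analogue of one direction of the birational invariance of symplectic uniruledness, due to Hu--Li--Ruan \cite{HLR}. Localization on a master space was applied to blow-ups by Fan \cite{Fan}, and unordered insertions appear in Givental's quantum $K$-theory \cite{Giv}. The use of Morava theories of large height in place of mod $p$ coefficients is due to Abouzaid--Blumberg \cite{AB} and Abouzaid--McLean--Smith \cite{AMS1,AMS2}. Distributing point conditions among real components is familiar from Welschinger's theory \cite{Wel}.

\section{Virtual classes in Morava $E$-theory}

This section adapts the virtual classes of \cite{AMS1,AMS2,Ch} to algebraic moduli stacks and records the properties we need.

\subsection{Coefficients}
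Let $E$ be the Lubin--Tate spectrum of height $h$ at the prime $2$. It is an even periodic, complex oriented $E_\infty$-ring. The ring $R=\pi_0E$ is complete, local and Noetherian, with maximal ideal $\mm\ni2$ and residue field $\kappa$. We use periodicity to place all Chern and Thom classes in degree $0$.

The cohomology of a stack is that of the homotopy type of its complex points. For a virtual bundle $\nu$ on $Y$, we write $E[Y^\nu]$ for the $K(h)$-localization of $E\wedge Y^\nu$. We write $D_k$ for the $k$-th extended power of $K(h)$-local $E$-modules.

Two facts are used throughout. First, since the height is finite, the series $[d](t)$ of the formal group law is nonzero in $\kappa[[t]]$ for $d\neq0$. Second, Chern classes on a proper Deligne--Mumford quotient stack are nilpotent modulo $\mm$. Indeed, the stack is covered by finitely many open sets homotopy equivalent to $BG$ with $G$ finite, and $E^0(BG)$ is a finite local $R$-algebra \cite{HKR}. On each open set, a Chern class is thus a root of a monic polynomial congruent to a power of the variable. The product of these polynomials annihilates the class globally.

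In particular, modulo $\mm$, the Chern classes of sums and tensor products are polynomials in the Chern classes of the terms.

\subsection{Real classes}
The group $C_2$ acts on the $E_\infty$-ring $E$ through the formal inverse. For $Y$ defined over $\RR$, let $E^*_\RR(Y)$ be the Borel equivariant cohomology, with $C_2$ acting on $Y$ by conjugation. Let $\sigma$ be the sign representation and $a_\sigma$ its Euler class. We use the following results of Hahn--Shi \cite[\S1]{HS}:
\begin{itemize}
\item[(H1)] $E$ is Real oriented, the periodicity class lifts to a unit of degree $1+\sigma$, and $E^0_\RR(\mathrm{pt})=R$.
\item[(H2)] $a_\sigma^N$ is nonzero in the $RO(C_2)$-graded coefficients for $N<2^{h+1}-1$.
\end{itemize}
Statement (H2) is read off from the differentials in \cite[Theorem 1.2]{HS}.

We denote by $\Lambda(Y)$ the image of $E^0_\RR(Y)\to E^0(Y)$, and call its elements \emph{real classes}. By (H1), $\Lambda(Y)$ is an $R$-subalgebra containing the Chern classes of all bundles defined over $\RR$.

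\subsection{Construction}
By a \emph{quasi-smooth stack} we mean a derived Deligne--Mumford stack $Z$, with tangent complex $T_Z$ in degrees $[0,1]$, which admits a closed immersion into a smooth proper Deligne--Mumford quotient stack $A$. Examples are the stacks of genus $0$ stable maps to smooth projective varieties. Fibre products are always derived. Group actions and real structures are required to extend to $A$, as they do in all our examples.

Write $A=\widetilde A/G$, with $\widetilde A$ a closed manifold and $G$ a compact Lie group acting with finite stabilizers. The transfer along $\widetilde A\to A$ defines the norm map
\[E[A^{-TA}]\longrightarrow (E\wedge\widetilde A^{-T\widetilde A})^{hG}.\]
It is an equivalence, because $K(h)$-local Tate constructions of finite groups vanish \cite{GS,HoS}; see \cite{AMS1,Ch}. The \emph{fundamental class} $[A]$ is the unique class whose transfer is the equivariant Pontryagin--Thom class of $\widetilde A$.

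Let $N$ be the normal bundle of $Z$ in $A$. Locally, $Z$ is the derived zero locus of a holomorphic section of a bundle extending $N$. Two such sections differ by a matrix equal to the identity along $Z$. Extend $N$ to a $C^\infty$ bundle near $Z$. A partition of unity produces a section which is locally a holomorphic defining section multiplied by a $C^\infty$ matrix equal to the identity along $Z$. We call such a section a \emph{chart}.

Germs of charts have zero set $Z$ and form a convex set. They define a collapse map $A_+\to Z^N$, which sends $[A]$ to a class $[Z]\in\pi_0E[Z^{-T_Z}]$.

Let $g\colon Z\to Y$ be a morphism to a smooth projective variety, and put $\nu=g^*T_Y-T_Z$. Following $[Z]\wedge\mathrm{id}$ by the collapse of $Z\times Y$ onto the graph of $g$ gives
\[\tau_g\colon E[Y]\longrightarrow E[Z^\nu].\]
With the Thom isomorphism, $\tau_g$ induces $g_*\colon E^0(Z)\to E^0(Y)$. When $Y$ is a point we write $\int_Z$.

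\subsection{Properties}
\begin{proposition}\label{p:virtual}
The maps $g_*$ are independent of choices and satisfy the following.
\begin{itemize}
\item[(i)] For morphisms $f_i\colon Z_i\to S$ and $g\colon Z_1\to Y$ to smooth projective varieties, push-forward from $Z_1\times_SZ_2$ satisfies
\[(g\circ\mathrm{pr}_1)_*(y_1y_2)=g_*(y_1\cdot f_1^*f_{2*}y_2).\]
\item[(ii)] Integrals of parallel classes are constant in families.
\item[(iii)] If $g$ is defined over $\RR$, then $\tau_g$ is $C_2$-equivariant.
\item[(iv)] Let $M$ be a quasi-smooth stack with an $S_k$-action and an equivariant morphism to $(Y\times B\mathbb G_m)^k$. For $c\in E^0((Z\times BU(1))^k_{hS_k})$, let
\[\theta\in E^0((Y\times BU(1))^k_{hS_k})\]
be the pull-back under $D_k(\tau_g\wedge\mathrm{id})$ of the product of $c$ with the Thom class. Then, for all $y\in E^0([M/S_k])$,
\[\int_{[M\times_{Y^k}Z^k/S_k]}y\,c=\int_{[M/S_k]}y\,\theta .\]
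\item[(v)] Let $T=\mathbb G_m$ act on $Z$. After replacing $T$ by a finite cover, the reduction of the equivariant integral $\int_Zy\in R[[t]]$ satisfies
\[\int_Zy=\int_{Z^T}\frac{y}{e(N^{\vir})}\qquad\text{in }\kappa((t)).\]
\end{itemize}
\end{proposition}

\begin{proof}
The characterization of $[A]$ by its transfer also applies to orbifolds with boundary. Pontryagin--Thom constructions compose, are multiplicative, and can be performed equivariantly and in families. Hence $[A]$ is independent of the presentation, multiplicative, equivariant for compact groups of symmetries, and compatible with collapse onto open subsets and suborbifolds.

Given two embeddings $Z\subset A$ and $Z\subset A'$, consider $Z\subset A\times A'$. It has a chart $(s,s')$, where $s$ is a chart in $A$ and $s'$ takes values in $TA'$, with derivative along $A'$ equal to the identity on $Z$. Near $Z$, the locus $s'=0$ projects isomorphically to $A$. This proves independence.

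For (i), a chart of $Z_1\times_SZ_2$ consists of charts of the factors and equations for the diagonal of $S$. For (ii), a path in the base gives a homotopy of charts. For (iii), average the chart.

For (iv), let $M\subset A_M$ be an equivariant embedding. Apply $[A]^{\wedge k}$ fibrewise to the fundamental class of $[A_M/S_k]$. The resulting class on $[A_M\times A^k/S_k]$ transfers to the equivariant Pontryagin--Thom class of $\widetilde A_M\times\widetilde A^k$, so it is the fundamental class. A chart for the fibre product consists of a chart of $M$ and $k$ copies of the equations defining $\tau_g$. The formula follows.

For (v), we argue as in \cite{GP}. Stabilizers on $A\setminus A^T$ are finite, so a power of some $[d](t)$ vanishes there. This power times any class on $A$ is pushed forward from $A^T$. Both $[d](t)$ and the normal Euler class become invertible after reducing modulo $\mm$ and inverting $t$, which gives the formula for $A$. Now take a circle invariant chart. On $A^T$ it takes values in the fixed part of $N$ and is a chart for $Z^T$, while the moving part of $N$ contributes its Euler class.
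\end{proof}

\section{The parity property and blow-ups}\label{s:blowup}

We define the parity property in \S\ref{s:def}. We construct a master space in \S\ref{s:master}, study its fixed loci in \S\ref{s:fixed}, and prove Theorem \ref{C} in \S\ref{s:proofC}.

\subsection{Stable maps with unordered conditions}\label{s:def}
Let $W$ be a smooth projective geometrically connected real variety with a polarization. A \emph{test stack} is a real quasi-smooth stack $Z$, possibly disconnected, with a real morphism $Z\to W$. For $b,k\geq0$, set
\[M_{b,k}(W,Z)=\big[\,\oM_{0,2+k}(W,b)\times_{W^k}Z^k\,/\,S_k\big].\]
Here $b$ is the degree, and the fibre product uses the last $k$ markings, called \emph{test markings}. Let $f\colon C\to W$ be the universal map and $\LL_i$ the cotangent line at the marking $p_i$.

\begin{definition}
A \emph{tautological $K$-class} on $M_{b,k}(W,Z)$ is an integral combination of the classes
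\begin{equation}\label{e:taut}
R\Gamma(C,f^*L),\qquad \LL_1^j\otimes\ev_1^*L,\qquad \LL_2^j\otimes\ev_2^*L,\qquad \sum_{i\geq3}\LL_i^j\otimes F_i .
\end{equation}
Here $L$ is a real line bundle on $W$, $j\in\ZZ$, and $F_i$ is the pull-back of a real algebraic $K$-class $F$ from the copy of $Z$ at $p_i$. The \emph{tautological classes} form the $R$-algebra generated by the Chern classes of tautological $K$-classes and by all $R$-valued functions of their ranks.\hfill$\Diamond$
\end{definition}

Rank functions allow us to prescribe the degree of each $L$, and the number of test markings on each real open and closed part of $Z$.

For $\alpha\in E^0(W)$, let $\rk\alpha\in R$ be its restriction to a complex point. Put
\[\Lambda^+(W)=\{\alpha\in\Lambda(W):\rk\alpha\in\mm\}.\]

\begin{definition}\label{d:parity}
The variety $W$ has the \emph{parity property} if, for every $b$, $k$ and $Z$, the following holds at all sufficiently large heights $h$: for every tautological class $a$ and every $\alpha\in\Lambda^+(W)$, the class $\ev_{1*}(a\cdot\ev_2^*\alpha)$ lies in $\Lambda^+(W)$.\hfill$\Diamond$
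\end{definition}

The push-forward is always real, by Proposition \ref{p:virtual}(iii). By Proposition \ref{p:virtual}(i), the condition therefore reads
\begin{equation}\label{e:parity}
\int_{\ev_1^{-1}(x)}a\cdot\ev_2^*\alpha\ \in\ \mm
\end{equation}
for one, or every, point $x\in W(\CC)$. It does not depend on the polarization.

\subsection{The master space}\label{s:master}
Assume that $W$ has the parity property. Let $\widetilde W$ be the blow-up of $W$ along a smooth real centre $Y$ of codimension at least $2$, with exceptional divisor $\mathcal E$. Choose a real line bundle $L$ on $W$ such that $N=L(-\mathcal E)$ is ample on $\widetilde W$.

Let $\cW$ be the blow-up of $\PP(L\oplus\cO)$ along the copy of $Y$ in the section with normal bundle $L$. The torus $T=\mathbb G_m$ acts by scaling the fibres. The fixed locus consists of a copy of $Y$ and two divisors, the \emph{ends}
\[S_0=\widetilde W,\qquad S_\infty=W .\]
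The normal bundle of $S_0$ is $N$. Fix $x\in W(\CC)\setminus Y$. Let $\ell\subset\cW$ be the fibre over $x$, and let $x_S$ be its point on the end $S$. All degrees are measured by an ample class on $\cW$.

We prove \eqref{e:parity} for $\widetilde W$ by induction on $b$. Fix $b,k,Z,\alpha$, and assume the statement in smaller degrees for all test stacks and all numbers of test markings.

The data extend to $\cW$ as follows. The invariant rational map $\cW\dashrightarrow\widetilde W$ is regular near $S_0\cup\ell$ and is the identity on $S_0$. Resolve it equivariantly over $\RR$,
\[\cW\xleftarrow{\ \pi\ }\Gamma\xrightarrow{\ \rho\ }\widetilde W,\]
with $\pi$ an isomorphism near $S_0\cup\ell$. Define
\[\widehat Z=Z\times_{\widetilde W}\Gamma\longrightarrow\cW,\qquad \widehat\alpha=\pi_*\rho^*\alpha\in E^0_T(\cW).\]
Write $\widehat\alpha|_{\cW^T}=\sum_j\alpha_jt^j$. The $\alpha_j$ are real, since the Borel construction is approximated by smooth real projective varieties. We have $\widehat\alpha|_{S_0}=\alpha$ and $\widehat\alpha|_\ell=\rk\alpha$. Hence
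\begin{equation}\label{e:ends}
\alpha_j|_S\in\Lambda^+(S)\quad\text{for both ends $S$ and all $j$}.
\end{equation}

Every real line bundle on $\widetilde W$ is a pull-back from $W$ twisted by exceptional divisors. It therefore extends equivariantly to $\cW$ with weight $0$ on $S_0$. So every tautological class $a$ extends to an equivariant tautological class $\widehat a$ on $M_{b,k}(\cW,\widehat Z)$ which restricts to $a$ on the maps to $S_0$.

\subsection{The fixed loci}\label{s:fixed}
For $b'\leq b$, $k'\leq k$ and an end $S$, let $F_{b',k'}(S)$ be the part of $M_{b',k'}(\cW,\widehat Z)^T$ where $f(p_1)\in S$. When $(b',S)=(b,S_0)$, we remove the open and closed locus of maps with image in $S_0$.

A class on $F_{b',k'}(S)$ is \emph{admissible} if it lies in the $R$-algebra generated by the Chern classes and rank functions of the weight components of $N^{\vir}$ and of equivariant tautological $K$-classes.

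\begin{lemma}\label{l:fixed}
For $h$ sufficiently large, every admissible class $c$ on $F_{b',k'}(S)$ satisfies
\[\ev_{1*}(c\cdot\ev_2^*\alpha_j)\in\Lambda^+(S)\quad\text{for all }j.\]
\end{lemma}

\begin{proof}
The class is real, so only its rank modulo $\mm$ is in question. We use induction on $b'$. Each component of a fixed map either maps to $\cW^T$ or covers an orbit closure, in which case we call it \emph{moving}. The weight of $\LL_1$ separates two cases.

The normal bundle of an end has a single weight. So a node which maps to an end and lies on a moving component has nonzero smoothing weight. Such a node persists along the fixed locus, and splitting it expresses the fixed locus as a fibre product over the end. The normalization sequence identifies the fixed parts of the tangent complexes, as in \cite{GP}.

\medskip\noindent$\bullet$ \textbf{The marking $p_1$ lies on a moving component.}
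We compute the rank on the fibre over $x_S$. There the component is a cover of $\ell$ of some degree $\delta$, totally ramified at both ends. The normal bundle of $\ell$ is equivariantly trivial, so this cover has moduli stack $B\mu_\delta$ and no obstruction. Let $S'$ be the opposite end.

If the cover is the whole curve, then $f(p_2)=x_{S'}$ and we conclude by \eqref{e:ends}. Otherwise the locus is the product of $B\mu_\delta$ with the fibre over $x_{S'}$ of $F_{b'',k'}(S')$, where $b''<b'$. Each $K$-class entering $c$ is the sum of a class from $B\mu_\delta$, the corresponding class of the remaining curve, and possibly the smoothing line of the node. The last is the tensor product of a line bundle on $B\mu_\delta$ with $\LL_1^{-1}$ of the remaining curve. Modulo $\mm$, the class $c$ is thus a sum of products of classes on $B\mu_\delta$ with admissible classes. The induction hypothesis applies.

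\medskip\noindent$\bullet$ \textbf{The marking $p_1$ lies on a component mapping to $S$.}
Let $C_0$ be the connected component of $f^{-1}(S)$ containing $p_1$, and let $b_0$ be its degree. If $S=S_0$ then $b_0<b$. The rest of $C$ is a union of \emph{branches}, each attached to $C_0$ along a moving component.

A branch not containing $p_2$ is a fixed stable map with one distinguished marking, the attaching point, and some unordered test markings lifted to $\widehat Z$. Branches of degree at most $b$ with at most $k$ test markings form a real quasi-smooth stack over $S$. Let $Z'$ be its disjoint union with the part of $\widehat Z^T$ over $S$. Then $Z'$ is a test stack for $S$.

If $p_2\in C_0$, our locus is a union of open and closed parts of the stacks $M_{b_0,l}(S,Z')$. If $p_2\notin C_0$, it is a union of open and closed parts of
\begin{equation}\label{e:split}
M_{b_0,l}(S,Z')\times_S F^{\mathrm{mov}}_{b'',k''}(S),\qquad b''\leq b',
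\end{equation}
where the second factor is the locus of the first case and records the branch containing $p_2$. The parts are specified by the total degree and the total number of test markings, so they are selected by rank functions.

Every $K$-class entering $c$ splits along the attaching nodes. For example, if $N_S$ is the normal bundle of $S$, then
\[N^{\vir}=R\Gamma(C_0,f^*N_S)+\sum_i\big(N_i^{\vir}-\ev_i^*N_S+\LL_i^{-1}\otimes\mathcal T_i\big).\]
The sum runs over the branches and the test markings on $C_0$. The class $N_i^{\vir}$ is the virtual normal bundle of the branch or of $\widehat Z^T$. The class $\mathcal T_i$ is the tangent line of the branch at the node, and is $0$ for a test marking. The classes \eqref{e:taut} split in the same way.

Modulo $\mm$, it follows that $c$ is tautological when $p_2\in C_0$, and is a sum of products of a tautological class and an admissible class on \eqref{e:split}. On \eqref{e:split}, we first push forward from the second factor using Proposition \ref{p:virtual}(i). By the first case, this inserts a class of $\Lambda^+(S)$ at the second marking of $C_0$. When $p_2\in C_0$, the insertion lies in $\Lambda^+(S)$ by \eqref{e:ends}. We conclude by the parity property of $W$ if $S=S_\infty$, and by the hypothesis in degrees less than $b$ if $S=S_0$.

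\medskip
Only finitely many triples $(b_0,l,Z')$ occur, and they do not depend on $h$. Hence one lower bound on $h$ suffices.
\end{proof}

\subsection{Proof of Theorem \ref{C}}\label{s:proofC}
Apply Proposition \ref{p:virtual}(v) to the class $\widehat a\cdot\ev_2^*\widehat\alpha$ on $\ev_1^{-1}(\ell)\subset M_{b,k}(\cW,\widehat Z)$. The integral lies in $\kappa[[t]]$.

The fixed locus consists of the maps to $S_0$ and the fibres of $F_{b,k}(S)$ over $x_S$. The coefficients of $\widehat a/e(N^{\vir})$ on the latter are admissible modulo $\mm$, so these fibres contribute zero by Lemma \ref{l:fixed}. The maps to $S_0$ form the fibre $\ev_1^{-1}(x)\subset M_{b,k}(\widetilde W,Z)$, with $N^{\vir}=H^0(C,f^*N)$. Therefore
\begin{equation}\label{e:nopole}
\int_{\ev_1^{-1}(x)}\frac{a\cdot\ev_2^*\alpha}{e(H^0(C,f^*N))}\ \in\ \kappa[[t]]
\end{equation}
for every tautological class $a$.

Since $N$ is ample, $H^0(C,f^*N)$ is a vector bundle of positive rank. It has a single weight $d\neq0$. We may assume that $a$ is supported where the rank has a fixed value $r$. Modulo nilpotents, the Euler class is $[d](t)^r$, which vanishes to some finite order $s>0$. The coefficient $w$ of $t^{-s}$ in its inverse is thus a nonzero constant plus a nilpotent tautological class. Replacing $a$ by $aw^{-1}$ in \eqref{e:nopole} and taking the coefficient of $t^{-s}$ gives \eqref{e:parity}. So $\widetilde W$ has the parity property.

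Now suppose that a variety with the parity property is birational to $B\times\PP^1$, with $B$ projective. By Hironaka's theorem, an iterated blow-up $W$ along smooth real centres has a birational morphism to $B\times\PP^1$. We have just shown that $W$ has the parity property.

Let $x$ be a general point of $W$. The fibre $F\cong\PP^1$ of $W\to B$ through $x$ has trivial normal bundle. Take $b=\deg F$, $k=0$ and $\alpha=c_1(\cO_{\PP^1}(1))$. Let $a$ be the rank function selecting the maps contracted in $B$. The corresponding part of $\ev_1^{-1}(x)$ is unobstructed, and $\ev_2$ identifies it with $F$. The integral \eqref{e:parity} is $1$ at every height, a contradiction.\hfill$\blacklozenge$

\section{Separating models}\label{s:model}

In this section we transport the integrals \eqref{e:parity} to a second real structure, for which the relevant curves are never real.

\subsection{Definition}
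Let $X$ be a smooth projective geometrically connected real variety such that $H^*(X(\CC),\ZZ)$ is torsion free.

\begin{definition}\label{d:model}
A \emph{separating model} of $X$ consists of a smooth projective real variety $X^*$, a connected component $\Sigma$ of $X^*(\RR)$, and a closed real subvariety $A\subset X^*$ disjoint from $\Sigma$, subject to the following conditions.
\begin{itemize}
\item[(i)] $X_\CC$ and $X^*_\CC$ are fibres of a smooth projective family over a smooth connected base. Every real line bundle on $X$ extends over the family to one which is real on $X^*$, and some such extension is relatively ample.
\end{itemize}
Fix a path in the base to identify $E^0(X)$ with $E^0(X^*)$. For all large $h$:
\begin{itemize}
\item[(ii)] $\Lambda(X)\subset\Lambda(X^*)$.
\item[(iii)] Every class in $\Lambda^+(X)$ is congruent modulo $\mm$ to the image of a class in $E^0_\RR(X^*,X^*\setminus A)$.\hfill$\Diamond$
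\end{itemize}
\end{definition}

\subsection{Preliminary results}
\begin{lemma}\label{l:free}
Let $M$ be a real quasi-smooth stack and $K\subset M$ a closed real substack whose coarse space has no real point. For $h$ sufficiently large, $\int_My\in\mm$ for all $y\in E^0_\RR(M,M\setminus K)$.
\end{lemma}

\begin{proof}
Conjugation acts freely on the compact coarse space of $K$. So a neighbourhood of $K$ maps equivariantly to the unit sphere of $N\sigma$, for some $N$ independent of $h$. The class $a_\sigma^N$ vanishes on this neighbourhood, hence $a_\sigma^Ny=0$. By Proposition \ref{p:virtual}(iii), $a_\sigma^N\int_My=0$. If $2^{h+1}-1>N$, then $\int_My$ is not a unit, by (H1) and (H2).
\end{proof}

\begin{lemma}\label{l:lift}
Let $\mathcal F$ be the $K(h)$-localization of a direct sum of copies of $E$, with its natural $C_2$-action. Let $\phi\colon E[X^*]\to\mathcal F$ be a map of $E$-modules whose coordinates lie in $\Lambda(X^*)$. Then $\phi$ lifts to an equivariant map.
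\end{lemma}

\begin{proof}
The cokernel of $\pi_0\mathcal F^{hC_2}\to\pi_0\mathcal F$ is derived $\mm$-complete, as both modules are. It vanishes modulo $\mm$, because the basis elements are in the image. By Nakayama's lemma it is zero.

Since $E^*(X^*)$ is finite free, $\phi$ is an element of $E^0(X^*)\otimes_R\pi_0\mathcal F$. The module $J=E^0(X^*)/\Lambda(X^*)$ is finitely generated. So $J\otimes_R\pi_0\mathcal F$ is a completed sum of copies of $J$, and embeds in their product. Thus $\phi$ maps to zero in it. We conclude that $\phi$ is a finite sum of products of a real class with an element of $\pi_0\mathcal F$, and both factors lift.
\end{proof}

\subsection{Proof of Theorem \ref{D}}
Fix $b$, $k$, a test stack $g\colon Z\to X$, and $\alpha\in\Lambda^+(X)$. Modulo $\mm$, a tautological class is a sum of products $a'c$, where $a'$ involves only the first three types in \eqref{e:taut} and $c$ only the last. We treat one product.

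Let $B$ be a finite product of copies of $\ZZ\times BU$, with the conjugation action. Choose an equivariant map $Z\to B$ classifying $\nu=g^*T_X-T_Z$ and the $K$-classes $F$ occurring in $c$. Then $c$ is pulled back from a real class $c_B$ on $(B\times BU(1))^k_{hS_k}$. Consider the composite
\[\phi\colon E[X]\xrightarrow{\ \tau_g\ }E[Z^\nu]\longrightarrow E[B^\nu].\]
Let $M_x(X)$ be the fibre of $\ev_1$ over $x$ in $[\oM_{0,2+k}(X,b)/S_k]$. By Proposition \ref{p:virtual}(iv), the integral \eqref{e:parity} equals
\begin{equation}\label{e:transport}
\int_{M_x(X)}a'\cdot\theta\cdot\ev_2^*\alpha ,
\end{equation}
where $\theta$ is the pull-back under $D_k(\phi\wedge\mathrm{id})$ of $c_B$ times the Thom class.

The test stack enters \eqref{e:transport} only through the homotopy class of $\phi$. By condition (i) and Proposition \ref{p:virtual}(ii), we may therefore transport the integral to $X^*$. We choose $x\in\Sigma$, so that $M_x(X^*)$ and $a'$ are real.

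By (H1) and the Schubert cell decomposition, $E[B^\nu]$ is equivariantly a module $\mathcal F$ as in Lemma \ref{l:lift}. The map $\phi$ is equivariant for the real structure of $X$, so its coordinates lie in $\Lambda(X)\subset\Lambda(X^*)$. By Lemma \ref{l:lift}, $\phi$ also lifts to an equivariant map for the real structure of $X^*$. Since $C_2$ acts on $E$ by $E_\infty$-maps, $D_k$ preserves equivariant maps. Hence $\theta$ is real for $X^*$.

By condition (iii), the integrand is now congruent modulo $\mm$ to the image of an equivariant class supported on $K=\ev_2^{-1}(A)$. By Lemma \ref{l:free}, it remains to see that the coarse space of $K$ has no real point.

Such a point gives a stable map $f\colon C\to X^*$ and an antiholomorphic automorphism $\iota$ of $C$, of finite order, which fixes $p_1,p_2$ and satisfies $f\circ\iota=\bar f$. Since $C$ is a tree, $\iota$ preserves every component and node of the chain from $p_1$ to $p_2$. On each of these components, place the two chain points at $0$ and $\infty$. Then $\iota(z)=\zeta\bar z$ with $|\zeta|=1$, which fixes a circle through $0$ and $\infty$. Thus $p_1$ and $p_2$ are joined by a path of fixed points, and $f$ maps this path into $X^*(\RR)$. So $f(p_2)\in\Sigma$, contradicting $f(p_2)\in A$.\hfill$\blacklozenge$

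\section{Quadric fibrations and intersections of two quadrics}\label{s:quadrics}

Throughout this section $n=2m+1\geq3$. We treat the simpler Theorem \ref{B} in \S\ref{s:B} and Theorem \ref{A} in \S\ref{s:pencil}--\ref{s:A}.

We write $H=c_1(\cO(1))$, and $l_j$ for the class of a $j$-plane. Recall that the $E$-cohomology of a smooth complex quadric is even, and is spanned by the powers of $H$ and the classes of linear subspaces.

\subsection{Proof of Theorem \ref{B}}\label{s:B}
If $f\geq0$, then $f$ is a sum of two squares. The quadric fibration has a section and is rational. If $f\leq0$, there is no real point. Assume from now on that $f$ changes sign.

Homogenize $f$ to a separable binary form $F$ of degree $2e\geq4$. A smooth projective model is
\[X=\{x_1^2+\dots+x_n^2=Fw^2\}\subset\PP(\cO^n\oplus\cO(-e))\longrightarrow\PP^1 .\]
The divisor $D=\{w=0\}$ is $\overline Q\times\PP^1$, where $\overline Q=\{\sum x_i^2=0\}$ has no real point. The singular fibres are cones over $\overline Q$.

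The complement of a smooth fibre is obtained from another smooth fibre by attaching cells of the odd dimension $n$. They are attached along vanishing cycles, each the difference of the two rulings. Hence $H^*(X(\CC),\ZZ)$ is torsion free, and the Picard group is generated by $\cO(1)$ and the fibre. Moreover, a class in $E^0(X)$ which vanishes on a smooth fibre is pushed forward from a fibre. It therefore has the form
\begin{equation}\label{e:vertical}
\sum_ia_iH^i\varphi+\sum_{j=0}^mb_j\lambda_j .
\end{equation}
Here $\varphi$ is the fibre class and $\lambda_j$ is the class of a $j$-plane in a fibre. These planes form a connected family, since monodromy exchanges the rulings.

Let $X^*$ be defined by a form of degree $2e$ with distinct real roots. Its real locus has $e\geq2$ components. Let $\Sigma$ be one of them, and let $C^*$ be a singular fibre whose vertex, its only real point, is not on $\Sigma$. Put $A=D\cup C^*$. Condition (i) of Definition \ref{d:model} holds for the family of all separable forms, in which $D$ is constant.

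Let $\alpha\in\Lambda(X)$, and let $C\subset X$ be a real singular fibre. The affine cone $C\setminus\overline Q$ is equivariantly contractible. So $(\alpha-\rk\alpha)|_C$ is the push-forward of a class $\beta\in\Lambda(\overline Q)$. Let $\beta_D$ be obtained by pulling $\beta$ back to $D$ and pushing forward to $X$. Then $\alpha-\rk\alpha-\beta_D$ vanishes on $C$, hence on nearby fibres, and has the form \eqref{e:vertical}.

In particular $\sum b_j\lambda_j$ is real on $X$. Restricting it to $D$ and pushing forward to $\overline Q$ shows that
\[\beta'=\sum_{j\geq1}b_jl_{j-1}\in\Lambda(\overline Q).\]
The blow-up of the vertex of $C^*$ is a $\PP^1$-bundle over $\overline Q$. Pull $\beta'$ back to it and push forward to $X^*$. This operation sends $l_{j-1}$ to the class of a $j$-plane blown up at a point, which is $\lambda_j$ plus a multiple of $\lambda_0$.

In $E^0(X^*)$, the class $\alpha-\rk\alpha$ is therefore the sum of $\beta_D$, the image of $\beta'$, a multiple of the vertex of $C^*$, and $\sum a_iH^i\varphi$. Each term lifts to $E^0_\RR(X^*,X^*\setminus A)$. This proves conditions (ii) and (iii). By Theorems \ref{C} and \ref{D}, $X$ is not ruled.\hfill$\blacklozenge$

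\subsection{Pencils without a real line}\label{s:pencil}
Let $X=\{q_0=q_1=0\}\subset\PP^{n+2}$ be smooth, with a real point and no real line. The \emph{index} of a nondegenerate real form is its number of negative squares.

\begin{lemma}
The pencil contains a form of index $1$ and no definite form.
\end{lemma}

\begin{proof}
A definite form would exclude real points. Suppose that every nondegenerate member has at least two squares of each sign. By Witt's theorem \cite{Witt}, a form of rank at least $3$ over $\RR(t)$ which is indefinite for almost all real $t$ is isotropic. Applied twice, this shows that $q_0+tq_1$ has Witt index at least $2$ over $\RR(t)$. By Amer's theorem \cite{Amer}, $q_0$ and $q_1$ then have a common isotropic subspace of dimension $2$ over $\RR$. This is a real line on $X$.
\end{proof}

Choose real numbers $\mu_1<0<\mu_2<\dots<\mu_{n+2}$ and define
\[X^*=\Big\{\,x_0^2=\sum_{i=1}^{n+2}x_i^2,\quad \sum_{i=1}^{n+2}\mu_ix_i^2=0\,\Big\}.\]
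It is smooth, and $X^*(\RR)$ has two components, distinguished by the sign of $x_0x_1$. Let $\Sigma$ be one of them. Let $A$ be the union of $X^*\cap\{x_0=0\}$, which has no real point, and a point of the other component.

The pencil of $X^*$ also contains a form of index $1$ and no definite form. All of its singular members are real. Condition (i) of Definition \ref{d:model} holds for the family of all smooth intersections of two quadrics, whose Picard groups are generated by $\cO(1)$.

\subsection{Transfer of classes between pencils}
Let $\cQ\to\PP^1$ and $\cQ^*\to\PP^1$ be the total spaces of the two pencils. They are the blow-ups of $\PP^{n+2}$ along $X$ and $X^*$. Choose a member of index $1$ in each, and identify both with one quadric $Q$ by real isometries.

\begin{proposition}\label{p:transfer}
For every $\gamma\in E^0_\RR(\cQ)$ there is $\gamma^*\in E^0_\RR(\cQ^*)$ with $\gamma^*|_Q=\gamma|_Q$.
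\end{proposition}

\begin{proof}
For $1\leq k\leq n+1$, let $T_k\subset\PP^{n+2}(\CC)\times[-1,1]$ be the $C_2$-space
\[-y_1^2-\dots-y_k^2+s\,y_{k+1}^2+y_{k+2}^2+\dots+y_{n+3}^2=0 .\]
Its ends are the standard quadrics $Q_k$ and $Q_{k+1}$ of indices $k$ and $k+1$.

Lift the circle $\PP^1(\RR)$ to a path of forms from the chosen form of index $1$ to its negative, of index $n+2$. The index stays in $[1,n+2]$ and changes by one at each singular member. The part of either pencil over $\PP^1(\RR)$ is thus a chain of copies of the $T_k$, glued end to end by real isometries. The last end $Q_{n+2}$ is glued to the first end $Q_1$ by an anti-isometry.

The reflections in $y_1$ and $y_{n+3}$ act on $T_k$ and generate the component group of the isometry group of either end. Changing the identifications one copy at a time, and deforming, we may assume that all gluings but the last are the identity.

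We claim that a class in $E^0_\RR(Q_1)$ restricted from $T_1$ is invariant under $PO(1,n+2)$. The complement of $\{y_2=0\}$ in $T_1$ contracts equivariantly: set $y_2=1$, and scale the other $y_i$ by $r$ and $s$ by $r^2$. So every class on $T_1$ is a constant plus a push-forward from $\{y_2=0\}$. The reflection in $y_2$ fixes this locus and is complex linear on its normal bundle, hence fixes the class. As this reflection generates $\pi_0PO(1,n+2)$, the claim follows. For such classes, neither the last gluing nor the identification of $Q$ with $Q_1$ matters.

Define $\gamma_k\in E^0_\RR(T_k)$ as the sum of the restrictions of $\gamma$ to the copies of $T_k$ in the chain of $\cQ$, with sign $+$ when the index increases and $-$ when it decreases. Put $\gamma_0=\gamma_{n+2}=0$. At each interior junction of index $k$, the two adjacent copies contribute cancelling terms to
\[\gamma_k|_{Q_k}-\gamma_{k-1}|_{Q_k}.\]
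Hence $\gamma_{k-1}$ and $\gamma_k$ agree on $Q_k$ for $2\leq k\leq n+1$. For the same reason, $\gamma_1|_{Q_1}$ and $\gamma_{n+1}|_{Q_{n+2}}$ are the restrictions of $\gamma$ to the first and last ends of the chain.

Now place $\gamma_k$ on every copy of $T_k$ in the chain of $\cQ^*$. These classes agree at all junctions, including the last one by the claim. By Mayer--Vietoris, they come from a class on the part of $\cQ^*$ over $\PP^1(\RR)$.

The pencil $\cQ^*$ has no singular member off $\PP^1(\RR)$. So the remaining part consists of two conjugate copies of the product of an open disc with $Q$. The obstruction to extending our class over it lies in the non-equivariant group $E^{-1}(Q)$, which is zero.
\end{proof}

\subsection{Proof of Theorem \ref{A}}\label{s:A}
The implications (i)$\Rightarrow$(ii)$\Rightarrow$(iii) are clear. By Theorems \ref{C} and \ref{D}, it remains to check conditions (ii) and (iii) of Definition \ref{d:model} for the varieties of \S\ref{s:pencil}.

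By the Lefschetz theorem, the integral cohomology of $X_\CC$ is torsion free. Since $X_\CC$ contains an $m$-plane, $E^0(X)$ has the basis
\[1,\ H,\ \dots,\ H^m,\ l_m,\ \dots,\ l_0 .\]
The span $I$ of the $l_j$ consists of the classes of topological codimension at least $m+1$, and injects into $E^0(\PP^{n+2})$ by push-forward. So the basis is preserved by parallel transport. For the inclusions $i$ of $X$ and $X^*$ into $Q$, the maps $i_*$ agree on $I$ and are injective on it.

\medskip\noindent$\bullet$ \textbf{Condition (ii).}
The powers of $H$ are real on both varieties, so let $\alpha\in\Lambda(X)\cap I$. Pull an equivariant lift of $\alpha$ back to $X\times\PP^1\subset\cQ$ and push it forward to $\cQ$. The resulting class restricts to a lift of $i_*\alpha$ on $Q$. Let $\gamma^*$ be given by Proposition \ref{p:transfer}.

By the blow-up formula, $\gamma^*$ is the sum of a class from $\PP^{n+2}$ and a class pushed forward from $X^*\times\PP^1$. Restricting to $Q$, and absorbing the powers of $H$, we obtain
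\[i_*\alpha=i_*\alpha^*+P(H),\qquad\alpha^*\in\Lambda(X^*)\cap I,\]
for a polynomial $P$ over $R$. Since $i_*I$ has codimension at least $m+2$, the polynomial involves only powers $H^j$ with $j\geq m+2$.

The pencil of $X^*$ has a member $Q'$ of index $m+2$, which contains a real $\PP^{m+1}$. For $m+2\leq j\leq n+1$, choose a real linear space $\Pi\subset Q'$ of codimension $j$ in $\PP^{n+2}$. Its class on $Q'$ restricts to an element $\omega_j\in\Lambda(X^*)\cap I$. As $X^*$ is the transverse intersection of $Q$ and $Q'$, we have $i_*\omega_j=H^j$. By injectivity, $\alpha-\alpha^*$ is a combination of the $\omega_j$. Thus $\alpha\in\Lambda(X^*)$.

\medskip\noindent$\bullet$ \textbf{Condition (iii).}
Let
\[\alpha=\sum_{i=0}^ma_iH^i+\sum_{i=0}^mb_il_i\ \in\ \Lambda^+(X).\]
Then $a_0\in\mm$, and $\sum b_il_i$ is real on $X^*$ by condition (ii). For $j\geq1$, its product with $H^j$ has an equivariant lift supported on $\{x_0=0\}$. For large $h$, Lemma \ref{l:free} gives
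\[b_j+\sum_{i>j}b_i\int_{\PP^{i-j}}1\ \in\ \mm .\]
By descending induction, $b_j\in\mm$ for all $j\geq1$. Hence
\[\alpha\equiv\sum_{i\geq1}a_iH^i+b_0l_0\pmod{\mm},\]
and every term on the right has an equivariant lift supported on $A$. So $X^*$ is a separating model of $X$, and $X$ is not ruled.\hfill$\blacklozenge$

\begin{thebibliography}{99}

\bibitem{AB} M.~Abouzaid and A.~Blumberg, \emph{Arnold conjecture and Morava K-theory}, arXiv:2103.01507.

\bibitem{AMS1} M.~Abouzaid, M.~McLean and I.~Smith, \emph{Complex cobordism, Hamiltonian loops and global Kuranishi charts}, arXiv:2110.14320.

\bibitem{AMS2} M.~Abouzaid, M.~McLean and I.~Smith, \emph{Gromov--Witten invariants in complex and Morava-local $K$-theories}, arXiv:2307.01883.

\bibitem{Amer} M.~Amer, \emph{Quadratische Formen \"uber Funktionenk\"orpern}, thesis, Mainz, 1976. See also D.~Leep, \emph{The Amer--Brumer theorem over arbitrary fields}, preprint, 2007.

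\bibitem{BP} O.~Benoist and A.~Pirutka, \emph{On the rationality of some real threefolds}, arXiv:2412.13624.

\bibitem{BW} O.~Benoist and O.~Wittenberg, \emph{Intermediate Jacobians and rationality over arbitrary fields}, arXiv:1909.12668.

\bibitem{Ch} M.~C.~Cheng, \emph{Poincar\'e duality in Morava K-theory for classifying spaces of orbifolds}, arXiv:1305.2731.

\bibitem{CTP} J.-L.~Colliot-Th\'el\`ene and A.~Pirutka, \emph{Certaines fibrations en surfaces quadriques r\'eelles}, arXiv:2406.00463.

\bibitem{CTPS} J.-L.~Colliot-Th\'el\`ene, A.~Pirutka and F.~Scavia, \emph{Vari\'et\'es r\'eelles connexes non stablement rationnelles}, arXiv:2505.21477.

\bibitem{CTSS} J.-L.~Colliot-Th\'el\`ene, J.-J.~Sansuc and P.~Swinnerton-Dyer, \emph{Intersections of two quadrics and Ch\^atelet surfaces I}, J. Reine Angew. Math. 373 (1987).

\bibitem{Fan} H.~Fan, \emph{Chern classes and Gromov--Witten theory of projective bundles}, Amer. J. Math. 143 (2021).

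\bibitem{Giv} A.~Givental, \emph{Permutation-equivariant quantum K-theory I}, Mosc. Math. J. 17 (2017).

\bibitem{GP} T.~Graber and R.~Pandharipande, \emph{Localization of virtual classes}, Invent. Math. 135 (1999).

\bibitem{GS} J.~Greenlees and H.~Sadofsky, \emph{The Tate spectrum of $v_n$-periodic complex oriented theories}, Math. Z. 222 (1996).

\bibitem{HS} J.~Hahn and X.~D.~Shi, \emph{Real orientations of Lubin--Tate spectra}, arXiv:1707.03413.

\bibitem{HKT} B.~Hassett, J.~Koll\'ar and Yu.~Tschinkel, \emph{Rationality of even-dimensional intersections of two real quadrics}, arXiv:2101.08931.

\bibitem{HT} B.~Hassett and Yu.~Tschinkel, \emph{Rationality of complete intersections of two quadrics}, arXiv:1903.08979.

\bibitem{HKR} M.~Hopkins, N.~Kuhn and D.~Ravenel, \emph{Generalized group characters and complex oriented cohomology theories}, J. Amer. Math. Soc. 13 (2000).

\bibitem{HoS} M.~Hovey and H.~Sadofsky, \emph{Tate cohomology lowers chromatic Bousfield classes}, Proc. Amer. Math. Soc. 124 (1996).

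\bibitem{HLR} J.~Hu, T.-J.~Li and Y.~Ruan, \emph{Birational cobordism invariance of uniruled symplectic manifolds}, Invent. Math. 172 (2008).

\bibitem{JS} L.~Ji and F.~Suzuki, \emph{Arithmetic and birational properties of linear spaces on intersections of two quadrics}, arXiv:2402.18857.

\bibitem{Wel} J.-Y.~Welschinger, \emph{Invariants of real symplectic 4-manifolds and lower bounds in real enumerative geometry}, Invent. Math. 162 (2005).

\bibitem{Witt} E.~Witt, \emph{Theorie der quadratischen Formen in beliebigen K\"orpern}, J. Reine Angew. Math. 176 (1937).

\end{thebibliography}

\end{document}
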